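\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\IH}{\mathbb H}
\newcommand{\IE}{\mathbb E}
\newcommand{\IR}{\mathbb R}
\newcommand{\IL}{\mathbb L}
\newcommand{\IB}{\mathbb B}
\newcommand{\IX}{\mathbb X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\sS}{\mathsf S}
\newcommand{\bz}{\mathbf z}
\newcommand{\np}{\nabla^\perp}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Determining Space-Time White Noise, and Rougher Forcing,\\
in the Navier--Stokes Equation With No-Slip Walls}
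\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Bayesian inference of the forcing and the initial condition of the 2D
Navier--Stokes equation in a bounded domain, from noisy Eulerian observations.
The prior on the forcing is white in time, with variance $\sigma_i^2$ in the
Stokes eigenmode of eigenvalue $\lambda_i$. Hoang, Law and Stuart showed that
the problem is well-posed if $\sum_i\sigma_i^2\lambda_i^{1/2+\epsilon}<\infty$.
We prove this whenever $\sigma_i^2\le C\lambda_i^\alpha$ for some
$\alpha<\frac12$. This covers space-time white noise, and forcing up to half a
derivative rougher. The main step is global well-posedness of the forward
problem in this range, with no-slip boundary conditions and without
renormalisation. It follows from an energy estimate in which each frequency
shell of the stochastic Stokes flow is transported by the solution itself. The
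proof also applies on the torus, where it passes the white noise threshold of
earlier work.
\end{abstract}

\section{Introduction}\label{sec:I}

In data assimilation it is common to represent model error by a random force,
and to infer this force, together with the initial state, from observations of
the flow. The Bayesian theory of inverse problems on function space
\cite{CDRS,Stuart} gives this procedure a meaning that does not depend on a
discretization. To apply it one must be able to solve the equations of motion,
up to the last observation time, for almost every force drawn from the prior.
The class of admissible priors is thus limited by what is known about the
forward problem.

The goal of this paper is to enlarge that class for the 2D Navier--Stokes
equation with no-slip boundary conditions. Let $(\lambda_i,e_i)$ be the
eigenpairs of the Stokes operator $A$, and let the force be the time derivative
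of
\begin{equation}\label{eq:W}
W(t)=\sum_{i\ge1}\sigma_i\,\omega_i(t)\,e_i,
\end{equation}
where the $\omega_i$ are independent Brownian motions. Hoang, Law and Stuart
\cite{HLS} proved that the posterior is well-defined, and locally Lipschitz in
the data, if $\sum_i\sigma_i^2\lambda_i^{1/2+\epsilon}<\infty$. For
$\sigma_i^2=\lambda_i^\alpha$ this means $\alpha<-\frac32$. We reach the same
conclusions, for the same observations, whenever
\[
\sigma_i^2\le C\lambda_i^\alpha\qquad\text{for some }\alpha<\tfrac12 .
\]
The case $\sigma_i\equiv1$ is space-time white noise. It is the prior behind
the simplest form of weak constraint 4DVAR, in which the model error is
penalised by its plain $L^2$ norm in space and time.

Once a measurable forward map is available, well-posedness of the posterior is
a soft matter \cite{Latz,Sprungk}. The difficulty is in the forward problem,
where the state of the art is as follows. With no-slip walls, the theory of
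Flandoli \cite{Flandoli} covers $\alpha<-\frac12$ (see \cite{Ferrari} for a
recent account), and Brze\'zniak and Li \cite{BL} admit rougher noise. These
works need the stochastic Stokes flow $z$ to be a function, which forces
$\alpha<0$. On the torus, Da Prato and Debussche \cite{DPD} treated $\alpha=0$
by means of an invariant Gaussian measure; see also \cite{ZZ}. That argument
rests on conservation of enstrophy, which fails at a no-slip wall. Hairer and
Rosati \cite{HR} replaced it, still on the torus, by an energy estimate, and
Hairer and Zhao \cite{HZ} sharpened the estimate using It\^o's formula. Both
need the regularity of white noise, and \cite{HR} points out that explosion is
not ruled out for even slightly rougher noise. For such noise, convex
integration gives global weak solutions in a class where uniqueness fails
\cite{LZ}. To our knowledge, Theorem \ref{t:forward} below is the first global
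well-posedness result for space-time white noise with no-slip walls, and the
first for $\alpha>0$ in either geometry.

As in \cite{DPD}, we subtract from the solution $z$ and a further explicit
term. The obstacle to an energy estimate for the remainder $v$ is the sweeping
term $v\cdot\nabla z$. In \cite{HR,HZ} it is removed by a corrector that is
linear in $v$, which works only at frequencies large compared with $v$. We
instead carry each dyadic shell of $z$ along the flow of the low modes of $v$,
with a damping proportional to the local strain. This flow is adapted and
preserves area, so It\^o's formula bounds the transported shell
\emph{independently of $v$}. The error made is linear in $v$, and gains a
factor of almost $k^{\alpha-1/2}$ at frequency $k$. The general idea of adapting
the stochastic objects to the solution is due to Bringmann and Cao \cite{BC},
in their work on the Abelian Higgs model. A second ingredient is that Stokes
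eigenfunctions are close to steady Euler flows, which makes renormalisation
unnecessary.

Scaling suggests that the forward problem should be well-posed for all
$\alpha<1$. We do not prove this. The range $\alpha<\frac12$ is exactly that in
which the nonlinearity of $z$ has finite variance at a fixed time (Remark
\ref{r:sharp}), so a different solution concept is needed beyond it. Also, our
estimate is probabilistic: unlike in \cite{HR}, the exceptional null set may
depend on the initial condition.

Section \ref{sec:F} treats the forward problem. Section \ref{sec:B} constructs
the posterior on the forcing, and section \ref{sec:C} adds the initial
condition to the unknowns.

\section{Forward Problem}\label{sec:F}

Subsections \ref{ss:over} and \ref{ss:spaces} fix the setting. Subsection
\ref{ss:sol} gives the solution concept, and subsection \ref{ss:cont} proves
continuous dependence. The transported Stokes flow is constructed in subsection
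\ref{ss:trans}, and is used in subsection \ref{ss:global} to obtain global
solutions.

\subsection{Overview}\label{ss:over}

Let $D\subset\IR^2$ be bounded, open and connected, with smooth boundary, and
let $d(x)$ be the distance to $\partial D$. Fix $T<\infty$. After rescaling we
may take the viscosity to be one. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$
for the norm and inner product of $L^2$. Let $\IH$ be the $L^2$ closure of the
divergence-free test fields, $\Pi$ the Leray projector, and $A=-\Pi\Delta$ the
Stokes operator with Dirichlet conditions. Its eigenvalues are
$0<\lambda_1\le\lambda_2\le\cdots$, with orthonormal eigenfunctions $e_i$. For
divergence-free fields, with $g$ vanishing on $\partial D$, set
\[
\la B(f,f'),g\ra=\int_D(f\cdot\nabla f')\cdot g=-\int_D(f\cdot\nabla g)\cdot f'.
\]
The equation is
\begin{equation}\label{eq:u}
du+Au\,dt+B(u,u)\,dt=dW,\qquad u(0)=u_0\in\IH,
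\end{equation}
with $W$ as in \eqref{eq:W}. The initial condition is either deterministic or
independent of $W$. The filtration is the one generated by $u_0$ and $W$. The
following is assumed throughout.

\begin{assumption}\label{a:noise}
There are $C<\infty$ and $\alpha<\frac12$ such that
$\sigma_i^2\le C\lambda_i^\alpha$ for all $i$.
\end{assumption}

Increasing $\alpha$, we may suppose that $0<\alpha<\frac12$ and
$\sigma_i^2\lambda_i^{-\alpha}\to0$. We fix $\beta$, and then $q$ close to $4$
and $p$ large, such that
\begin{equation}\label{eq:exp}
\alpha<\beta<\frac12,\qquad 2<q<4<p<\infty,\qquad
\frac14<\frac1r:=\frac1q+\frac1p<\frac{1-\beta}2 .
\end{equation}
Constants implied by $\lesssim$ may depend on $D$, $T$, the constant in
Assumption \ref{a:noise} and the exponents. They never depend on $u_0$, on a
frequency or on a truncation level.

Let $W^n$ be the sum of the first $n$ terms of \eqref{eq:W}. With $W^n$ in
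place of $W$, equation \eqref{eq:u} has a unique solution $u^n$, continuous in
$\IH$ and with $\nabla u^n\in L^2((0,T)\times D)$. Moreover $u^n(t)$ is a
continuous function of $u_0$ and $W^n|_{[0,t]}$; see \cite[Proposition 1,
Theorem 1]{HLS}. In particular $u^n$ is adapted. We will show that $u^n$
converges.

\subsection{Function Spaces}\label{ss:spaces}

For $s\in\IR$ let $\IH^s$ be the space with norm $\|f\|_s=\|A^{s/2}f\|$. Then
$\|f\|_1=\|\nabla f\|$, and $\|f\|_{H^s(D)}\lesssim\|f\|_s$ for $s\ge0$, by
elliptic regularity for the Stokes system \cite{Temam} and interpolation. In
particular $\IH^{1/2}\subset L^4$. We put
\[
\IL_t=L^4(0,t;\IH^{1/2}).
\]
The letters $k,k',l$ denote dyadic numbers $1,2,4,\dots$. Let
$I_k=\{i:k^2\le\lambda_i/\lambda_1<4k^2\}$, let $P_k$ be the projection onto
the span of $\{e_i\}_{i\in I_k}$, and define $P_{\le k}$ and $P_{>k}$
accordingly. The zero extension of $f\in\IH$ is divergence-free in $\IR^2$.
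Hence $f=\np\psi[f]$ for a unique stream function $\psi[f]$ of mean zero on
$D$, where $\np=(-\partial_2,\partial_1)$.

\begin{lemma}\label{l:eig}
Let $\psi_i=\psi[e_i]$, $h_i=\Delta\psi_i+\lambda_i\psi_i$ and
$d_k=\max(d,1/k)$. Each $h_i$ is harmonic. For $m\ge0$ and $\epsilon>0$ we have,
pointwise in $D$,
\[
\sum_{i\in I_k}|e_i|^2\lesssim k^2,\qquad
\sum_{i\in I_k}|\nabla^m\psi_i|^2\lesssim k^{2m+\epsilon},\qquad
\sum_{i\in I_k}|\nabla^mh_i|^2\lesssim k^{4+\epsilon}d_k^{-2m}.
\]
In particular $\#I_k\lesssim k^2$.
\end{lemma}

\begin{proof}
The curl of the eigenvalue equation reads $\Delta h_i=0$. Let
$f=\sum_{i\in I_k}c_ie_i$ with $\|f\|=1$. Agmon's inequality gives
$\|\nabla^mf\|_\infty\lesssim k^{m+1}$. Morrey's inequality gives
$\|\psi[f]\|_\infty\lesssim\|f\|_{L^s}\lesssim k^{1-2/s}$ for any $s>2$. So the
harmonic function $h=\sum c_ih_i=\Delta\psi[f]+\psi[Af]$ satisfies
$\|\nabla^mh\|_\infty\lesssim k^{2+m+\epsilon/2}$. By the interior estimates it
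also satisfies $|\nabla^mh|\lesssim d^{-m}k^{2+\epsilon/2}$. At a fixed point of
$D$, take the supremum over $(c_i)$.
\end{proof}

We will use the Sobolev inequality
\begin{equation}\label{eq:sob}
\|f\|_\infty\lesssim k^{2/s}\bigl(\|f\|_{L^s}+k^{-1}\|\nabla f\|_{L^s}\bigr),
\qquad s>2 .
\end{equation}
Combined with Lemma \ref{l:eig}, for large $s$, it shows that for independent
centred Gaussians $c_i$ of variance at most one,
\begin{equation}\label{eq:gauss}
\Bigl\|\,\bigl\|\nabla^m\textstyle\sum_{i\in I_k}c_i\psi_i\bigr\|_\infty
\Bigr\|_{L^p(\Omega)}\lesssim k^{m+\epsilon}.
\end{equation}
We also need Hardy's inequalities \cite[Section 1.4.4]{Grisvard}
\begin{equation}\label{eq:hardy}
\|g/d\|\lesssim\|g\|_1,\qquad
\|d^{-\beta}\nabla g\|+\|d^{-1-\beta}g\|\lesssim\|g\|_{1+\beta},
\end{equation}
and the two bounds
\begin{equation}\label{eq:B}
\|B(f,f')\|_{-1}\le\bigl\||f||f'|\bigr\|,\qquad
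\|B(\np\psi,f)\|_{-1}\le\|\psi\|_\infty\|\nabla f\|.
\end{equation}
The second follows from
$\la B(\np\psi,f),g\ra=-\sum_j\int\psi\,\np g_j\cdot\nabla f_j$.

Finally, let $\IB$ be the Banach space of $z\in\IH^{-1}$ for which
\[
\|z\|_\IB=\sum_kk^{-\beta}\bigl(\|P_kz\|_\infty+k\|\psi[P_kz]\|_\infty\bigr)<\infty .
\]

\begin{lemma}\label{l:prod}
$\|B(z,v)\|_{-1}+\|B(v,z)\|_{-1-\beta}\lesssim\|z\|_\IB\|v\|_{1/2}$.
\end{lemma}

\begin{proof}
We may suppose that $z=P_kz=\np\psi$ with $\|z\|_\infty+k\|\psi\|_\infty\le
k^\beta$, and that $\|v\|_{1/2}=1$. Let $b=P_{\le k}v$, so that
$\|v-b\|\lesssim k^{-1/2}$ and $\|\nabla b\|\lesssim k^{1/2}$. By \eqref{eq:B},
the terms $B(z,v-b)$, $B(v-b,z)$ and $B(z,b)$ are $O(k^{\beta-1/2})$ in
$\IH^{-1}$. Now let $\|g\|_{1+\beta}=1$ and $g'=P_{\le k}g$. Then
$|\la B(b,z),g-g'\ra|\le k^\beta\|b\|\|\nabla(g-g')\|\lesssim1$. Integrating
by parts,
\[
|\la B(b,z),g'\ra|\lesssim\|\psi\|_\infty
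\bigl(\|\nabla b\|\|\nabla g'\|+\|b\|\|\nabla^2g'\|\bigr)
\lesssim k^{\beta-1}(k^{1/2}+k^{1-\beta})\lesssim1 .\qedhere
\]
\end{proof}

\subsection{Solution Concept}\label{ss:sol}

The stochastic Stokes flow is $z=\sum_ia_ie_i$, where
$a_i(t)=\sigma_i\int_0^te^{-\lambda_i(t-s)}d\omega_i(s)$. For $i\in I_k$,
\begin{equation}\label{eq:cov}
0\le c_i(t,s):=\IE\,a_i(t)a_i(s)\lesssim k^{2\alpha-2}e^{-\lambda_1k^2|t-s|}.
\end{equation}
Since $\sum_i\sigma_i^2\lambda_i^{-1-\beta+\epsilon}<\infty$ for small
$\epsilon$, the paths of $z$ lie in $C([0,T];\IH^{-\beta})$
\cite[Chapter 5]{DPZ}. Let $z^n=\sum_{i\le n}a_ie_i$, and define
\begin{gather*}
N^n=B(z^n,z^n)-\IE B(z^n,z^n),\qquad
Y^n(t)=-\int_0^te^{-(t-s)A}N^n(s)\,ds,\\
F^n=B(z^n,Y^n)+B(Y^n,z^n)+\IE B(z^n,z^n).
\end{gather*}
Expanding $B(u^n,u^n)$, we find that $v^n=u^n-z^n-Y^n$ solves
\begin{equation}\label{eq:v}
\frac{dv}{dt}+Av+B(v+Y,v+Y)+B(z,v)+B(v,z)+F=0,\qquad v(0)=u_0,
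\end{equation}
with $(z,Y,F)$ replaced by $\bz^n=(z^n,Y^n,F^n)$. By \eqref{eq:B} and Lemma
\ref{l:prod}, every term of \eqref{eq:v} makes sense for $v\in\IL_T$ and for
any triple $(z,Y,F)$ in
\[
\cD=L^p\bigl(0,T;\ \IB\times(\IH\cap L^4)\times\IH^{-1-\beta}\bigr).
\]
We understand \eqref{eq:v} in the mild sense.

To pass to the limit in $\bz^n$ we first study
$\IE B(z^n,z^n)=\sum_{i\le n}c_i(t,t)B(e_i,e_i)$. The obvious bound on the sum
below is $k^2$, which is not enough for any $\alpha\ge0$.

\begin{lemma}\label{l:mean}
For $\epsilon>0$,
$\sum_{i\in I_k}|\la B(e_i,e_i),g\ra|\lesssim k^{3/2-\beta+\epsilon}\|g\|_{1+\beta}$.
Consequently $\IE B(z^n,z^n)$ converges in $\IH^{-1-\beta}$, uniformly in time.
\end{lemma}

\begin{proof}
We have $e_i\cdot\nabla e_i=\frac12\nabla|e_i|^2-\Delta\psi_i\nabla\psi_i$ and
$\lambda_i\psi_i=h_i-\Delta\psi_i$. Since
$\int\Delta\psi_i\,g\cdot\nabla\Delta\psi_i=0$, it follows that
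\[
\la B(e_i,e_i),g\ra=-\frac1{\lambda_i}\int\Delta\psi_i\;g\cdot\nabla h_i
=\frac1{\lambda_i}\int\nabla\psi_i\cdot\nabla(g\cdot\nabla h_i).
\]
By Cauchy--Schwarz in $i$, Lemma \ref{l:eig} and \eqref{eq:hardy}, the sum is
at most a constant times
\[
k^{1+\epsilon}\int\frac{|\nabla g|+|g|/d}{d_k}
\lesssim k^{1+\epsilon}\|d^\beta/d_k\|\,\|g\|_{1+\beta}
\lesssim k^{3/2-\beta+\epsilon}\|g\|_{1+\beta}.
\]
The last claim follows from \eqref{eq:cov}, because $2\alpha<\beta+\frac12$.
\end{proof}

\begin{proposition}\label{p:data}
The triples $\bz^n$ converge in $L^p(\Omega;\cD)$ to a limit $\bz=(z,Y,F)$.
Moreover $B(z^n,z^n)$ converges in $L^p(\Omega\times(0,T);\IH^{-1-2\beta})$,
and $Y^n\to Y$ in $L^p(\Omega;C([0,T];\IH))$.
\end{proposition}

\begin{proof}
We first prove bounds that are uniform in $n$ and $t$, and drop the index $n$.
All the random variables are polynomials of degree at most three in Gaussians,
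with values in a Hilbert space, so all their moments are comparable
\cite[Chapter 5]{Janson}. By \eqref{eq:gauss} and \eqref{eq:cov},
$\IE\|z(t)\|_\IB^p\lesssim1$.

\emph{The quadratic term.} Let $g=P_lg$ and $b_{ij}=\la B(e_i,e_j),g\ra$. Sum
$b_{ij}^2$ over the pairs with one index in $I_k$ and the other in $I_{k'}$,
where $k\le k'$. We use Bessel's inequality in one index and Lemma \ref{l:eig}
in the other. From $b_{ij}=-\la e_j,e_i\cdot\nabla g\ra$ we get the bound
$k^2l^2\|g\|^2$. From $b_{ij}=\la e_i\cdot\nabla e_j,g\ra$ and orthonormality of
the $\lambda_j^{-1/2}\nabla e_j$ we get the bound $k^2k'^2\|g\|^2$. Hence, as
$0<\alpha<\frac12$,
\begin{equation}\label{eq:N}
\IE\la N,g\ra^2\le2\sum_{i,j}\IE a_i^2\,\IE a_j^2\,b_{ij}^2
\lesssim\sum_{k\le k'}k^{2\alpha}k'^{\,2\alpha-2}\min(k',l)^2\|g\|^2
\lesssim l^{4\alpha}\|g\|^2 .
\end{equation}
Thus $\IE\|P_lN\|^2\lesssim l^{2+4\alpha}$, and $N$ has all moments in
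$\IH^{-1-2\beta}$. Since $\|e^{-tA}f\|\lesssim t^{-1/2-\beta}\|f\|_{-1-2\beta}$,
this bounds $Y$ in $C([0,T];\IH)$. Next, each component of $P_lY(t,x)$ has the
form $\int_0^t\la N(s),g_s\ra ds$, where $g_s=P_lg_s$ and, by Lemma
\ref{l:eig}, $\|g_s\|\lesssim le^{-\lambda_1l^2(t-s)}$. By \eqref{eq:N} its
$L^2(\Omega)$ norm is $O(l^{2\alpha-1})$. Summing over $l$ gives, for almost
every $x$,
\begin{equation}\label{eq:Y}
\IE|Y(t,x)|^p\lesssim1 .
\end{equation}

\emph{The cubic term.} Let $\Theta=B(z,Y)+B(Y,z)$. We claim that
\begin{equation}\label{eq:Theta}
\IE\|P_l\Theta(t)\|^2\lesssim l^{2+2\alpha},
\end{equation}
which bounds $\Theta$ in $\IH^{-1-\beta}$. The part of $P_l\Theta$ that comes
from $P_{\le l}z$ has norm $\lesssim l\|P_{\le l}z\|_{L^4}\|Y\|_{L^4}$. It
satisfies \eqref{eq:Theta}, by Lemma \ref{l:eig} and \eqref{eq:Y}. Write
$\sS g=\nabla g+(\nabla g)^T$. The remaining part, tested against $g=P_lg$, is
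\[
-{\sum_i}'a_i(t)V_i,\qquad V_i=\la e_i,(\sS g)Y(t)\ra,
\]
where the prime restricts the sum to the shells $k>l$. Each $V_i$ is in the
second Wiener chaos, so the sum has components in the third and first chaoses.

The $a_i(t)$ are orthogonal, and symmetrisation does not increase the norm of a
kernel. So the third chaos component has variance at most
\[
3{\sum_i}'\IE a_i^2\,\IE V_i^2\lesssim l^{2\alpha-2}\,\IE\|(\sS g)Y\|^2
\lesssim l^{2\alpha}\|g\|^2 .
\]
Summing over $g=e_j$, $j\in I_l$, gives $l^{2+2\alpha}$.

By Wick's formula the first chaos component is $-\int_0^t\la z(s),R_sg\ra ds$,
where
\[
R_sg=\Pi{\sum_i}'c_i(t,s)(\sS g_{i,s})e_i,\qquad
g_{i,s}=e^{-(t-s)A}\Pi\bigl((\sS g)e_i\bigr).
\]
We have $\sum_{i\in I_k}\|\nabla g_{i,s}\|^2\lesssim(t-s)^{-1}k^2\|\nabla g\|^2$.
By Cauchy--Schwarz in $i$, the shell $k$ therefore contributes at most a
constant times $k^{2\alpha}(t-s)^{-1/2}e^{-\lambda_1k^2(t-s)}\|\nabla g\|$ to
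$\|R_sg\|$. Hence, in operator norm,
\[
\int_0^t\|R_sP_l\|\,ds\lesssim l\sum_{k>l}k^{2\alpha-1}\lesssim l^{2\alpha}.
\]
For the modes of $P_{\le l}z$ we use the operator norm of $R_sP_l$. For the
others we use its Hilbert--Schmidt norm, which is $\lesssim l\|R_sP_l\|$. This
gives
\[
\IE\|P_lR_s^*z(s)\|^2=\sum_j\IE a_j(s)^2\,\|P_lR_s^*e_j\|^2
\lesssim l^{2\alpha}\|R_sP_l\|^2 .
\]
By Minkowski's inequality the first chaos contributes $O(l^{6\alpha})$ to
\eqref{eq:Theta}. As $6\alpha\le2+2\alpha$, the claim follows.

\emph{Convergence.} The objects $z$, $N$, $Y$ and $\Theta$ are multilinear in
$z$. The estimates above hold without change if each factor $z$ is replaced by a
sum $\sum_{i\in S}a_ie_i$ over its own finite set $S$, and each such factor
contributes $\sup_{i\in S}\sigma_i\lambda_i^{-\alpha/2}$ to the bound on the
norm. This supremum tends to zero as $\min S\to\infty$. So the sequences are
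Cauchy, and Lemma \ref{l:mean} completes the proof.
\end{proof}

\begin{definition}\label{d:sol}
A solution of \eqref{eq:u} on $[0,T]$ is a process $u=z+Y+v$ such that, almost
surely, $v\in\IL_T$ solves \eqref{eq:v} with the triple $\bz$ of Proposition
\ref{p:data}.
\end{definition}

\subsection{Continuity of the Forward Map}\label{ss:cont}

If $f'+Af=g_1+g_2$, then for $t\le T$
\begin{equation}\label{eq:lin}
\|f\|_{C([0,t];\IH)}+\|f\|_{\IL_t}\lesssim
\|f(0)\|+\|g_1\|_{L^2(0,t;\IH^{-1})}+\|g_2\|_{L^r(0,t;\IH^{-1-\beta})}.
\end{equation}
For $g_2=0$ this is the energy estimate, combined with
$\|f\|_{1/2}^2\le\|f\|\|f\|_1$. For $g_2$ it follows from Young's inequality,
\eqref{eq:exp}, and the bound $\|e^{-tA}g\|_s\lesssim
t^{-(1+\beta+s)/2}\|g\|_{-1-\beta}$ with $s=0,\frac12$. In particular every
solution $v\in\IL_T$ of \eqref{eq:v} is continuous in $\IH$.

\begin{proposition}\label{p:stab}
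Let $v,\tilde v\in\IL_T$ solve \eqref{eq:v} with data $(u_0,\bz)$ and
$(\tilde u_0,\tilde\bz)$ in $\IH\times\cD$. If the norms of $v,\tilde v$ in
$\IL_T$ and of $\bz,\tilde\bz$ in $\cD$ are at most $R$, then
\[
\|v-\tilde v\|_{C([0,T];\IH)}+\|v-\tilde v\|_{\IL_T}
\le C(R)\bigl(\|u_0-\tilde u_0\|+\|\bz-\tilde\bz\|_\cD\bigr).
\]
\end{proposition}

\begin{proof}
Let $\Delta_0$ be the bracket on the right. Put $f=\|v-\tilde v\|_{1/2}$ and
$g=\|v+Y\|_{L^4}+\|\tilde v+\tilde Y\|_{L^4}$. By \eqref{eq:lin}, \eqref{eq:B}
and Lemma \ref{l:prod},
\[
\|v-\tilde v\|_{C([0,t];\IH)}+\|f\|_{L^4(0,t)}
\lesssim(1+R)\Delta_0+\|gf\|_{L^2(0,t)}+R\|f\|_{L^q(0,t)}.
\]
On an interval $J$ the last two terms contribute at most
$(\|g\|_{L^4(J)}+R|J|^{1/q-1/4})\|f\|_{L^4(J)}$. Split $[0,T]$ into intervals on
which this bracket is small. Their number is bounded in terms of $R$, and the
result follows by induction over them.
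\end{proof}

\subsection{The Transported Stokes Flow}\label{ss:trans}

In this subsection $n$ is fixed and dropped from the notation. Thus
$\sigma_i=0$ for $i>n$, and $v=v^n$ is adapted and belongs to
$C([0,T];\IH)\cap L^2(0,T;\IH^1)$. By Lemma \ref{l:prod}, the only product in
\eqref{eq:v} that is not controlled in $\IH^{-1}$ is $B(v,z)$. We remove it one
shell at a time. Fix $k$, and let
\[
b=P_{\le k}v,\qquad G=\mathbf 1_D\sum_{m=1}^6k^{1-m}|\nabla^mb|,\qquad
\gamma=C_0\,\Gamma_k*G,\qquad\Gamma_k(x)=\frac{k^2}{(1+k^2|x|^2)^2},
\]
where $C_0\ge1$ will be chosen depending only on $D$. Then, on $\overline D$,
\begin{equation}\label{eq:gamma}
\sum_{m=1}^4k^{1-m}|\nabla^mb|\le\frac C{C_0}\gamma,\qquad
|\nabla^m\gamma|\le C_mk^m\gamma,\qquad
\|\gamma\|\le CC_0\|\nabla b\|,
\end{equation}
with $C$ and $C_m$ independent of $C_0$. The first bound follows from the local
Sobolev inequality
$|f(x)|\lesssim\sum_{m\le2}k^{2-m}\int_{D\cap\{|y-x|<1/k\}}|\nabla^mf|$, which
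holds under the cone condition \cite[Lemma 4.15]{AF}. The second holds because
it holds for $\Gamma_k$. The third follows from Young's inequality and
$\|b\|_m\lesssim k^{m-1}\|b\|_1$.

On scalar functions define the damped transport operator
\[
\cT f=b\cdot\nabla f+\gamma f .
\]
Its coefficients are adapted, continuous in time and smooth in space. The flow
$X_t$ of $b$ consists of area-preserving diffeomorphisms of $\overline D$ that
fix $\partial D$. Choose $\theta\in C_c^\infty(D)$ with $\theta=1$ where
$d\ge1/k$, and with $|\nabla^m\theta|\lesssim k^m$ for $m\ge0$. For
$t,\tau\in[0,T]$ put
\[
\psi^\tau(t)=\sum_{i\in I_k}e^{-\lambda_i(\tau-t)}a_i(t)\psi_i
=\sum_{i\in I_k}\sigma_i\psi_i\int_0^te^{-\lambda_i(\tau-s)}d\omega_i(s).
\]
This is a martingale in $t$, and $\np\psi^\tau(\tau)=P_kz(\tau)$. Define
$\chi^\tau$ and $\eta^\tau$, pathwise, by
\begin{equation}\label{eq:chi}
\partial_t\chi^\tau=-\cT\eta^\tau,\qquad\eta^\tau=\theta\psi^\tau+\chi^\tau,
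\qquad\chi^\tau(0)=0 .
\end{equation}
This is a linear transport equation for $\chi^\tau$, solved along $X_t$. The
solution is $C^1$ in $t$, and smooth with compact support in $D$. It is smooth
in $\tau$, being a finite sum of terms $e^{-\lambda_i\tau}\chi_i(t)$. Our
corrector is
\[
\phi_k(\tau)=\np\chi^\tau(\tau),\qquad
\phi_k\in C^1([0,T];\IH^1),\qquad\phi_k(0)=0 .
\]
Thus $P_kz+\phi_k$ is obtained by letting each increment of the noise first
diffuse and then be transported. For $t\le\tau$ set
\[
\Lambda(t,\tau)=\sum_{m=0}^3k^{-m}\bigl(\|\nabla^m\eta^\tau(t)\|_\infty
+\|\nabla^m\psi^\tau(t)\|_\infty\bigr)+k^{-2}\|\partial_\tau\psi^\tau(t)\|_\infty .
\]
The essential point is that the next bound does not involve $v$.

\begin{lemma}\label{l:ito}
If $C_0$ is large enough, then
$\|\Lambda(t,\tau)\|_{L^p(\Omega)}\lesssim k^{\beta-1}e^{-\lambda_1k^2(\tau-t)}$.
\end{lemma}

\begin{proof}
The terms in $\psi^\tau$ are covered by \eqref{eq:gauss} and \eqref{eq:cov}. For
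$\eta=\eta^\tau$, with $\tau$ fixed, consider the vector of scaled derivatives
$\cJ\eta=((C_0k)^{-|a|}\partial^a\eta)_{|a|\le4}$. Leibniz' rule gives
$\cJ\cT\eta=\cT\cJ\eta+\mathcal M\cJ\eta$, for a matrix field $\mathcal M$ with
\[
|\mathcal M|\le C\sum_{m=1}^4\bigl((C_0k)^{1-m}|\nabla^mb|
+(C_0k)^{-m}|\nabla^m\gamma|\bigr)\le\frac{C'}{C_0}\gamma,
\]
by \eqref{eq:gamma}. Fix $C_0\ge C'$, so that $\gamma+\mathcal M$ is nonnegative
as a quadratic form. For $x\in D$ let $U_t=\cJ\eta(t,X_t(x))$. Since $X_t(x)$ is
adapted and $C^1$ in $t$, It\^o's product rule and \eqref{eq:chi} give
\[
dU=-(\gamma+\mathcal M)(t,X_t(x))\,U\,dt
+\sum_{i\in I_k}\sigma_ie^{-\lambda_i(\tau-t)}\cJ(\theta\psi_i)(X_t(x))\,d\omega_i,
\qquad U_0=0 .
\]
By Lemma \ref{l:eig}, the sum of the squares of the noise coefficients is at
most the deterministic function
$g(t)=Ck^{2\alpha+\epsilon}e^{-2\lambda_1k^2(\tau-t)}$. For $s\ge4$, It\^o's
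formula yields
\[
d|U|^s\le\tfrac12s(s-1)|U|^{s-2}g\,dt+d(\text{local martingale}).
\]
After localisation, H\"older's inequality and Fatou's lemma then give
\[
(\IE|U_t|^s)^{2/s}\lesssim\int_0^tg\lesssim
k^{2\alpha-2+\epsilon}e^{-2\lambda_1k^2(\tau-t)} .
\]
Integrate over $x$. As $X_t$ preserves area, the same bound holds for
$(\IE\|\cJ\eta(t)\|_{L^s}^s)^{2/s}$. Now apply \eqref{eq:sob}, with $s\ge p$ and
$\epsilon$ chosen so that $\alpha+\epsilon/2+2/s\le\beta$.
\end{proof}

\begin{lemma}\label{l:error}
Let $E_k=\phi_k'+A\phi_k+B(v,P_kz+\phi_k)$. There are random variables
$\Xi_k\ge0$, with $\sum_k\IE\,\Xi_k\lesssim1$, such that for all $t\le T$
\[
\|E_k\|_{L^2(0,t;\IH^{-1})}+\|\phi_k\|_{\IL_t}\le\Xi_k\|v\|_{L^q(0,t;\IH^{1/2})}.
\]
\end{lemma}

\begin{proof}
Write $f=\|v\|_{1/2}$. By \eqref{eq:gamma} and \eqref{eq:hardy},
\begin{equation}\label{eq:small}
\|\nabla b\|+\|\gamma\|+\|b/d\|+k\|v-b\|\lesssim k^{1/2}f .
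\end{equation}
We will show that, with $Q(\tau)=k^{5/2}\int_0^\tau\Lambda(t,\tau)f(t)\,dt$,
\begin{equation}\label{eq:pointwise}
\|\phi_k(\tau)\|_{1/2}\lesssim Q(\tau),\qquad
\|E_k(\tau)\|_{-1}\lesssim Q(\tau)+k^{1/2}\Lambda(\tau,\tau)f(\tau).
\end{equation}

\emph{The corrector.} Since $\|\nabla^mb\|\lesssim k^m\|v\|$, we have
$\|\nabla^m\cT\eta^\tau\|\lesssim k^{m+1}\Lambda\|v\|$ for $m\le2$. Integrating
\eqref{eq:chi} in $t$ gives $\|\phi_k\|\lesssim k^{-1/2}Q$ and
$\|\phi_k\|_1\lesssim k^{1/2}Q$. The first bound in \eqref{eq:pointwise} follows
by interpolation.

\emph{The commutator.} Let $\xi^\tau=(\partial_\tau-\Delta)\chi^\tau$ and
$H=(\partial_\tau-\Delta)(\theta\psi^\tau)$. The coefficients of $\cT$ do not
depend on $\tau$, so \eqref{eq:chi} gives
\begin{equation}\label{eq:xi}
\partial_t\xi^\tau+\cT\xi^\tau=[\Delta,\cT]\eta^\tau-\cT H,\qquad\xi^\tau(0)=0 .
\end{equation}
By \eqref{eq:gamma}, pointwise in $D$,
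\[
|[\Delta,\cT]\eta|=|\Delta b\cdot\nabla\eta+2\nabla b:\nabla^2\eta
+\eta\Delta\gamma+2\nabla\gamma\cdot\nabla\eta|\lesssim k^2\Lambda\gamma .
\]
The term $H$ is the effect of the wall. We have
$H=\theta h-[\Delta,\theta]\psi^\tau$, where $h=(\partial_\tau-\Delta)\psi^\tau$
is a linear combination of the $h_i$. So $h$ is harmonic, with
$\|h\|_\infty\lesssim k^2\Lambda$, and hence $d|\nabla h|\lesssim k^2\Lambda$.
The derivatives of $\theta$ are supported where $d\le1/k$. It follows that
$|H|+d|\nabla H|\lesssim k^2\Lambda$, and so
\[
|\cT H|\lesssim k^2\Lambda\,(|b|/d+\gamma).
\]
Now take the inner product of \eqref{eq:xi} with $\xi^\tau$. Using
$\la\cT\xi,\xi\ra\ge0$ and \eqref{eq:small}, we obtain
\begin{equation}\label{eq:xibound}
\|\xi^\tau(\tau)\|\lesssim Q(\tau).
\end{equation}

\emph{The error.} In this step everything is evaluated at $t=\tau$. By
\eqref{eq:chi},
\[
\frac d{d\tau}\bigl[\chi^\tau(\tau)\bigr]-\Delta\chi+b\cdot\nabla\eta=\xi-\gamma\eta .
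\]
Apply $\np$, and use
$\np(b\cdot\nabla\eta)=b\cdot\nabla\np\eta-\np\eta\cdot\nabla b$. We have
$P_kz+\phi_k=\np\eta+\zeta$, where $\zeta=\np((1-\theta)\psi)$. Therefore, in
$\IH^{-1}$,
\[
E_k=\np(\xi-\gamma\eta)+B(\np\eta,b)+B(b,\zeta)+B(v-b,\np\eta+\zeta).
\]
Here $|\np\eta|+|\zeta|\lesssim k\Lambda$, and $\zeta$ is supported where
$d\le1/k$. So \eqref{eq:B} gives
\[
\|E_k\|_{-1}\lesssim\|\xi\|+\Lambda\bigl(\|\gamma\|+\|\nabla b\|+\|b/d\|+k\|v-b\|\bigr).
\]
With \eqref{eq:small} and \eqref{eq:xibound}, this proves \eqref{eq:pointwise}.

\emph{Integration in time.} Let $\kappa(s)=k^2e^{-\lambda_1k^2s}\mathbf1_{s\ge0}$,
and write $\Lambda(t,\tau)=k^{\beta-3}\kappa(\tau-t)\bar\Lambda(t,\tau)$. Put
\[
M_1(\tau)=\bar\Lambda(\tau,\tau),\qquad
M_2(\tau)=\Bigl(\int_0^\tau\kappa(\tau-t)\bar\Lambda(t,\tau)^p\,dt\Bigr)^{1/p}.
\]
By Lemma \ref{l:ito}, $\IE\|M_j\|_{L^p(0,T)}^p\lesssim1$. The last term of
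\eqref{eq:pointwise} is $k^{\beta-1/2}M_1f$. Since $r>2$, its $L^2(0,t)$ norm is
$\lesssim k^{\beta-1/2}\|M_1\|_{L^p}\|f\|_{L^q(0,t)}$. By H\"older's inequality,
$Q\le k^{\beta-1/2}M_2\,(\kappa*f^{p'})^{1/p'}$, where $1/p+1/p'=1$. Let
$1/s=1/4-1/p$ and $1-1/a=p'(1/q-1/s)$. Young's inequality and
$\|\kappa\|_{L^a}\lesssim k^{2(1-1/a)}$ give
\[
\|(\kappa*f^{p'})^{1/p'}\|_{L^s(0,t)}\lesssim k^{2(1/q-1/s)}\|f\|_{L^q(0,t)}
=k^{2/r-1/2}\|f\|_{L^q(0,t)}.
\]
Hence $\|Q\|_{L^4(0,t)}\lesssim k^{\beta-1+2/r}\|M_2\|_{L^p}\|f\|_{L^q(0,t)}$.
We may thus take
\[
\Xi_k=Ck^{\beta-1+2/r}\bigl(\|M_1\|_{L^p(0,T)}+\|M_2\|_{L^p(0,T)}\bigr).
\]
The exponent of $k$ is negative, by \eqref{eq:exp}.
\end{proof}

\subsection{Global Solutions}\label{ss:global}

\begin{proposition}\label{p:apriori}
There are constants $C,m$ and random variables $\Xi^n\ge1$, with
$\IE\,\Xi^n\le C$, such that
\[
\|v^n\|_{\IL_T}\le(1+\|u_0\|)\exp\bigl(C(\Xi^n)^m\bigr).
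\]
The constants do not depend on $n$ or $u_0$.
\end{proposition}

\begin{proof}
Drop the index $n$, and let $\Xi=1+\|\bz\|_\cD+\sum_k\Xi_k$. Its expectation is
bounded, by Proposition \ref{p:data} and Lemma \ref{l:error}. Let $y$ solve
$y'+Ay=-F$ with $y(0)=0$. Since $\frac34+\frac\beta2<1$, Young's inequality
gives $\|y\|_{L^p(0,T;\IH^{1/2})}\lesssim\Xi$. Put
\[
w=v-y-\sum_k\phi_k .
\]
Only finitely many $\phi_k$ are nonzero. From \eqref{eq:v} and the definition of
$E_k$,
\[
w'+Aw+B(v,w)=-\sum_kE_k-B(v,y+Y)-B(Y,v+Y)-B(z,v),\qquad w(0)=u_0 .
\]
By Lemma \ref{l:error}, \eqref{eq:B} and Lemma \ref{l:prod}, the norm of the
right hand side in $L^2(0,t;\IH^{-1})$ is
$\lesssim\Xi^2+\Xi\|v\|_{L^q(0,t;\IH^{1/2})}$.

For fixed $n$ we have $F\in L^2(0,T;\IH^{-1})$. Hence $w\in L^2(0,T;\IH^1)$ and
$w'\in L^2(0,T;\IH^{-1})$, and the energy identity applies. As
$\la B(v,w),w\ra=0$, it bounds $\|w\|_{\IL_t}$. Adding back $y$ and the
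$\phi_k$, we arrive at the \emph{linear} inequality
\[
\|v\|_{\IL_t}\le C_1\bigl(\|u_0\|+\Xi^2+\Xi\|v\|_{L^q(0,t;\IH^{1/2})}\bigr),
\qquad t\le T .
\]
Let $\varkappa=1/q-1/4>0$, and choose $t_*$ with $C_1\Xi t_*^\varkappa=\frac12$.
For $t\le t'\le\min(t+t_*,T)$,
\[
\|v\|_{L^q(0,t';\IH^{1/2})}\le T^\varkappa\|v\|_{\IL_t}+t_*^\varkappa\|v\|_{\IL_{t'}} .
\]
Therefore $\|v\|_{\IL_{t'}}\lesssim\|u_0\|+\Xi^2+\Xi\|v\|_{\IL_t}$. Iterating
this $O(\Xi^{1/\varkappa})$ times proves the claim, with $m=1+1/\varkappa$.
\end{proof}

\begin{theorem}\label{t:forward}
Under Assumption \ref{a:noise}, for every $T<\infty$ and every $u_0\in\IH$,
deterministic or independent of $W$, equation \eqref{eq:u} has a unique solution
$u$ on $[0,T]$ in the sense of Definition \ref{d:sol}. It is adapted, and in
probability
\[
u^n\to u\ \text{ in }C([0,T];\IH^{-\beta}),\qquad
u^n-z^n\to u-z\ \text{ in }C([0,T];\IH).
\]
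Moreover $B(u^n,u^n)$ converges in probability in $L^1(0,T;\IH^{-2})$. With this
limit as $B(u,u)$, equation \eqref{eq:u} holds when tested against each $e_i$.
\end{theorem}

\begin{proof}
By Propositions \ref{p:data} and \ref{p:apriori}, the norms $\|\bz^n\|_\cD$ and
$\|v^n\|_{\IL_T}$ are bounded in probability, and $\bz^n\to\bz$ in probability.
By Proposition \ref{p:stab}, $v^n$ is then Cauchy in probability in
$\IL_T\cap C([0,T];\IH)$. Its limit $v$ is adapted. By \eqref{eq:B} and Lemma
\ref{l:prod} each term of \eqref{eq:v} converges, so $v$ solves \eqref{eq:v}.
Uniqueness follows from Proposition \ref{p:stab}. The remaining statements
follow from Proposition \ref{p:data}, on expanding $u^n=z^n+Y^n+v^n$ and
$B(u^n,u^n)$.
\end{proof}

Under the hypothesis of \cite{HLS}, the continuity theorem proved there shows
that $u^n$ converges to the solution constructed in that paper. The two
solutions therefore coincide.

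\begin{remark}[Periodic boundary conditions]
Theorem \ref{t:forward}, and Theorems \ref{t:post} and \ref{t:joint} below, also
hold for mean-zero fields on the torus. There $h_i=0$, so that $B(e_i,e_i)=0$
and Lemma \ref{l:mean} is trivial. In subsection \ref{ss:trans} one takes
$\theta\equiv1$ and extends $G$ periodically. Then $H$ and $\zeta$ vanish, and
Hardy's inequality is not needed. Everything else is unchanged.
\end{remark}

\begin{remark}[The exponent $\frac12$]\label{r:sharp}
Let $\sigma_i^2=\lambda_i^{1/2}$, let $t>0$, and let $g\ne0$ be a
divergence-free test field. Then the variance of $\la B(z^n,z^n)(t),g\ra$ tends
to infinity, so no deterministic counterterm can make it converge in
$L^2(\Omega)$. Indeed the variance equals
$\frac12\sum_{i,j\le n}c_i(t,t)c_j(t,t)\la(\sS g)e_i,e_j\ra^2$, and
$c_i(t,t)\gtrsim_t\lambda_i^{-1/2}$. So it suffices to show that
$K=A^{-1/4}\Pi(\sS g)A^{-1/4}$ is not Hilbert--Schmidt.

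The matrix $\sS g$ is traceless and not identically zero, so it has a positive
eigenvalue at some $x_0\in D$. Stretching a stream function along the
eigenvector gives a divergence-free test field $f_0$ on $\IR^2$ with
$\int f_0\cdot\sS g(x_0)f_0>0$. For large $k$, disjoint translates of
$f_0(k\,\cdot)$ in a small fixed ball around $x_0$ span a space of dimension
$\gtrsim k^2$. On this space
$\la(\sS g)f,f\ra\gtrsim\|f\|^2\gtrsim k^{-1}\|f\|_{1/2}^2$. By the min-max
principle the $j$th positive eigenvalue of $K$ is $\gtrsim j^{-1/2}$, as
required. This shows that our solution concept stops at $\alpha=\frac12$. It
does not show that \eqref{eq:u} is ill-posed there.
\end{remark}

\section{Bayesian Inverse Problem for the Forcing}\label{sec:B}

We now fix $u_0\in\IH$ and infer $W$. Subsection \ref{ss:prior} describes the
prior, subsection \ref{ss:like} the likelihood, and subsection \ref{ss:post} the
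posterior.

\subsection{Prior}\label{ss:prior}

The prior $\rho$ is the law of \eqref{eq:W}. Under Assumption \ref{a:noise} we
have $\sum_i\sigma_i^2\lambda_i^{-2}<\infty$, so $\rho$ is a Gaussian measure on
$\IX=C([0,T];\IH^{-2})$. Every prior admitted in \cite{HLS} has bounded
$\sigma_i$, and is therefore included.

\subsection{Likelihood}\label{ss:like}

Fix times $t_1,\dots,t_J\in(0,T]$ and fields $\ell_1,\dots,\ell_K\in\IH$.
Although $u(t)$ need not belong to $\IH$, it can be tested against any
$\ell\in\IH$. Indeed $u(t)-z(t)\in\IH$, and the series
$\la z(t),\ell\ra=\sum_ia_i(t)\la e_i,\ell\ra$ converges in $L^2(\rho)$ by
\eqref{eq:cov}. Hence, by Theorem \ref{t:forward}, the continuous maps
$\cG^n(W)=(\la u^n(t_j),\ell_m\ra)_{j,m}$ converge in $\rho$-probability to
\[
\cG(W)=\bigl(\la u(t_j),\ell_m\ra\bigr)_{j,m}\in\IR^{JK}.
\]
In particular $\cG$ has a Borel version on $\IX$. The data are
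$\delta=\cG(W)+\vartheta$, where $\vartheta\sim N(0,\Sigma)$ is independent of
$W$ and $\Sigma$ is positive definite. The negative log likelihood is
\[
\Phi(W;\delta)=\tfrac12\bigl|\Sigma^{-1/2}(\delta-\cG(W))\bigr|^2 .
\]

\subsection{Posterior}\label{ss:post}

\begin{theorem}\label{t:post}
Under Assumption \ref{a:noise}, the conditional law of $W$ given $\delta$ is the
probability measure $\rho^\delta$ defined by
\[
\frac{d\rho^\delta}{d\rho}=\frac1{Z(\delta)}\exp\bigl(-\Phi(W;\delta)\bigr),
\qquad Z(\delta)>0 .
\]
For every $R$ there is a constant $c_R$ such that
\[
d_{\rm Hell}(\rho^\delta,\rho^{\delta'})\le c_R|\delta-\delta'|
\qquad\text{for }|\delta|,|\delta'|\le R .
\]
If $\rho_n^\delta$ is the posterior obtained with $\cG^n$ in place of $\cG$, then
$\sup_{|\delta|\le R}d_{\rm Hell}(\rho^\delta_n,\rho^\delta)\to0$.
\end{theorem}

\begin{proof}
Given Theorem \ref{t:forward}, the argument is standard
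\cite{Stuart,Latz,Sprungk}, and needs no moments of $\cG$. The pair $(W,\delta)$
has density proportional to $e^{-\Phi}$ with respect to the product of $\rho$
and Lebesgue measure. The formula for the conditional law follows by Fubini's
theorem.

The function $\varphi(x)=\exp(-\frac14|\Sigma^{-1/2}x|^2)$ takes values in
$(0,1]$, and is globally Lipschitz with some constant $L$. Put
$f_\delta=\varphi(\delta-\cG)$. With all norms taken in $L^2(\rho)$, we have
$\|f_\delta-f_{\delta'}\|\le L|\delta-\delta'|$. So $Z(\delta)=\|f_\delta\|^2$ is
positive and continuous, and hence bounded below on balls. Moreover
\[
\sqrt2\,d_{\rm Hell}(\rho^\delta,\rho^{\delta'})
=\Bigl\|\frac{f_\delta}{\|f_\delta\|}-\frac{f_{\delta'}}{\|f_{\delta'}\|}\Bigr\|
\le\frac{2\|f_\delta-f_{\delta'}\|}{\|f_\delta\|}
\le\frac{2L}{\sqrt{Z(\delta)}}\,|\delta-\delta'| .
\]
For the last claim, replace $f_{\delta'}$ by $\varphi(\delta-\cG^n)$. Its
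distance from $f_\delta$ is at most $\|\min(1,L|\cG-\cG^n|)\|$, which does not
depend on $\delta$ and tends to zero.
\end{proof}

\section{Including the Initial Condition}\label{sec:C}

Suppose finally that $u_0$ is also unknown. Let $\varrho$ be any Borel
probability measure on $\IH$; it need not be Gaussian or have any moments. Take
$\mu=\varrho\otimes\rho$ as the prior on $\IH\times\IX$, and regard $\cG^n$,
$\cG$ and $\Phi$ as functions of $(u_0,W)$.

\begin{theorem}\label{t:joint}
Under Assumption \ref{a:noise}, the conditional law $\mu^\delta$ of $(u_0,W)$
given $\delta$ has density proportional to $\exp(-\Phi(u_0,W;\delta))$ with
respect to $\mu$. In the Hellinger metric it is locally Lipschitz in $\delta$,
and it is the limit, locally uniformly in $\delta$, of the posteriors obtained
from $\cG^n$.
\end{theorem}

\begin{proof}
Theorem \ref{t:forward} allows a random initial condition independent of $W$.
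So the continuous maps $\cG^n$ converge to $\cG$ in $\mu$-probability. The proof
of Theorem \ref{t:post} uses nothing else, and applies with $\mu$ in place of
$\rho$.
\end{proof}

\end{document}
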